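# Higher rank Anosov quotients have no square-integrable joint eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be an Anosov, or more generally a transverse, subgroup of a semisimple Lie group G of real rank at least two. We prove that the invariant differential operators on Γ\G/K have no square-integrable joint eigenfunction, tempered or not. The proof also shows that L²(Γ\G) is tempered unless the parabolic type of Γ is that of a root, and that the Laplacian has purely absolutely continuous spectrum for many types. Finally, we construct Zariski dense Borel Anosov subgroups of SL₃(ℝ) that are not tempered, which disproves a conjecture of Kim, Minsky and Oh.

## 1. Introduction

### Setting

Let $G=KAN$ be a connected semisimple Lie group with finite centre and real rank $r\ge2$. Put $X=G/K$, and let $P=MAN$ be the minimal parabolic subgroup. Write $\Pi$ for the simple restricted roots, $\mathfrak a^+$ for the closed Weyl chamber, and $\rho$ for the half sum of positive roots with multiplicity. Let $W$ be the Weyl group, represented in $K$, and let $\iota=-w_0$ be the opposition involution. Let $\kappa:G\to\mathfrak a^+$ be the Cartan projection.

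Fix a nonempty set $\theta=\iota\theta\subset\Pi$, with parabolic subgroup $P_\theta$, so that $P_\Pi=P$. A discrete subgroup $\Gamma<G$ is **$\theta$-transverse** if:

- $\alpha(\kappa(\gamma))\to\infty$ as $\gamma\to\infty$ in $\Gamma$, for every $\alpha\in\theta$;
- any two distinct points of the limit set $\Lambda_\theta\subset G/P_\theta$ are opposite.

Here $\Lambda_\theta$ consists of the limits of $k_jP_\theta$ along sequences of distinct elements $\gamma_j\in k_je^{\kappa(\gamma_j)}K$, with $k_j\in K$. All $\theta$-Anosov and relatively $\theta$-Anosov groups, and all their subgroups, are $\theta$-transverse (see [CZZ]). *Borel Anosov* means $\theta=\Pi$.

The irreducible spherical unitary representations $\pi_\lambda$ of $G$ have parameters $\lambda\in\mathfrak a^*_{\mathbb C}/W$ satisfying
$$-\bar\lambda\in W\lambda. \tag{1}$$
We choose representatives measurably, with $\operatorname{Re}\lambda$ dominant. A function $u\in L^2(\Gamma\backslash X)$ generates a subrepresentation $\int^\oplus\pi_\lambda\,d\mu_u(\lambda)$ of $L^2(\Gamma\backslash G)$. The finite measure $\mu_u$ is the joint spectral measure of $u$ for the invariant differential operators. Its atoms correspond to $L^2$ joint eigenfunctions. The positive Laplacian acts by $|\rho|^2-|\operatorname{Re}\lambda|^2+|\operatorname{Im}\lambda|^2$.

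Let $\delta_\rho(\Gamma)$ be the abscissa of convergence of $\sum_\gamma e^{-s\rho(\kappa(\gamma))}$. By [LWW], the following are equivalent: $L^2(\Gamma\backslash G)$ is tempered; every $\mu_u$ is carried by $i\mathfrak a^*$; $\delta_\rho(\Gamma)\le1$.

### Previous results

In rank one, every non-tempered convex cocompact quotient has an $L^2$ eigenfunction. Edwards, Fraczyk, Lee and Oh [EFLO, Question 1.1] ask whether a Zariski dense non-lattice in a group without rank one factors can have any $L^2$ Laplace eigenfunction. The best previous results that I know are these.

- There is no *positive* $L^2$ eigenfunction (Edwards–Oh [EO] for Borel Anosov groups, [EFLO] in the setting of the question).
- Noncompact Anosov quotients have no $L^2$ joint eigenfunction with *tempered* parameter (Weich–Wolf [WW]).
- Kim, Minsky and Oh [KMO, Conjecture 1.14] conjectured that $\delta_\rho\le1$ for all Borel Anosov groups in higher rank. Lutsko, Weich and Wolf [LWW] proved this except for the root system $A_2$.
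- Wolf [Wo] proved temperedness for $\theta$-Anosov groups whenever $\theta$ contains two $\iota$-orbits. Dey, Kim and Oh [DKO] proved it when the limit set has small dimension.

Thus joint eigenfunctions had been excluded only for quotients known to be tempered. Non-tempered Zariski dense Anosov groups do exist, in $\mathrm{SO}(n,2)$ [FO].

### New results

For a dominant root $\beta$, put $\theta_\beta=\{\alpha\in\Pi:\langle\alpha,\beta\rangle\neq0\}$. A simple group has at most two such sets. For $\mathrm{SL}_n$ the only one is $\{\alpha_1,\alpha_{n-1}\}$.

Call a nonzero $\omega\in\mathfrak a^*$ **admissible** if it is dominant, $\iota$-invariant and orthogonal to $\Pi\setminus\theta$, and $\langle\omega,\alpha\rangle/\langle\alpha,\alpha\rangle\in\mathbb Z$ for all roots $\alpha$. We will use the following condition on $\theta$.

> $(*)$ There are an admissible $\omega$ and a root $\alpha$, with $\langle\alpha,\omega\rangle>0$, spanning a plane whose only roots are multiples of $\alpha$.

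**Theorem A.** *Let $r\ge2$, let $\Gamma<G$ be $\theta$-transverse, and let $u\in L^2(\Gamma\backslash X)$.*

*(a) If $Z\subset\mathfrak a^*$ has zero $(r-1)$-dimensional Hausdorff measure, then $\mu_u\{\operatorname{Im}\lambda\in Z\}=0$. In particular, $\Gamma\backslash X$ has no nonzero $L^2$ joint eigenfunction, $L^2(\Gamma\backslash G)$ has no irreducible spherical subrepresentation, and the Laplacian has no eigenvalue of finite multiplicity.*

*(b) If $\theta$ is not of the form $\theta_\beta$, then $L^2(\Gamma\backslash G)$ is tempered. If $\theta=\theta_\beta$, then the non-tempered part of $\mu_u$ is carried by $\mathbb R_{>0}\beta+i\beta^\perp$.*

*(c) If $(*)$ holds, then $\mu_u$ is absolutely continuous on $i\mathfrak a^*$, and the Laplacian has purely absolutely continuous spectrum. Condition $(*)$ holds whenever $\theta$ contains three $\iota$-orbits. For $\mathrm{SL}_n$ over $\mathbb R$, $\mathbb C$ or $\mathbb H$ with $n\ge5$, it holds for every $\theta\ne\{\alpha_1,\alpha_{n-1}\}$.*

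**Theorem B.** *For every genus at least two, there is a Zariski dense Borel Anosov surface group $\Gamma<\mathrm{SL}_3(\mathbb R)$ of that genus with $\delta_\rho(\Gamma)>1$.*

Theorem A(a) settles the joint eigenvalue problem for all Anosov subgroups in higher rank, without assuming Zariski density. Theorem A(c) answers the question of [EFLO] for the groups it covers. That question remains open for general discrete subgroups, and I do not exclude Laplace eigenvalues of infinite multiplicity when $(*)$ fails. Theorem B disproves the conjecture of [KMO], and shows that the exception in (b) occurs in type $A_2$.

### Method

Bouclet [Bo] excludes a threshold eigenvalue on asymptotically hyperbolic manifolds using only data at infinity. He first gains regularity in the tangential variables. Square-integrability removes the leading term of the radial equation, and iterating that equation then gives superexponential decay. Unique continuation at infinity [Ma] finishes the proof.

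We run this argument along each simple root fibre of $G/P$ (Section 2). The result is that a joint eigenfunction is too large to be square-integrable along any direction in a closed half-space of some flat. In higher rank, transversality forces each such half-space to contain a wandering direction (Section 4).

Other ideas used are wandering neighbourhoods [WW], the thickenings and packing obstructions of Kapovich–Leeb–Porti [KLP], and the Gindikin–Karpelevich factorization. Lemma 1 is related to the uniqueness theorems of Oshima [Os] and van den Ban–Schlichtkrull [BS].

The proof of Theorem B is independent of the rest. It deforms Barbot's representation [Ba]. Deformations of that representation are also studied in [BD] and [NH], and [NH] considers their Hilbert entropy.

## 2. Unique continuation along Bruhat cells

In this section the rank may be one. Let $I(\lambda)$ be the space of smooth functions on $G$ with $f(xman)=a^{-\lambda-\rho}f(x)$, with the action $\sigma_\lambda(g)f=f(g^{-1}\cdot)$. Restriction to $K$ identifies it with $C^\infty(K/M)$. Let $\mathbf 1_\lambda$ be the vector equal to $1$ on $K$. Supports are regarded as subsets of $G/P$.

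For any $w\in W$, the invariant pairing of $I(-\lambda)$ with $I(\lambda)$ is
$$\langle S,f\rangle=\int_KSf=\int_{w\bar Nw^{-1}}S(xw)f(xw)\,dx.$$
Write $I(-\lambda)^{-\infty}$ for the continuous dual of $I(\lambda)$. We use Kostant's theorem [Ko]:

> **(K)** If $\operatorname{Re}\lambda$ is dominant, then $\mathbf 1_\lambda$ generates the $(\mathfrak g,K)$-module of $K$-finite vectors in $I(\lambda)$.

Put $N_w=N\cap w\bar Nw^{-1}$ and $\bar N_w=\bar N\cap w\bar Nw^{-1}$. The Bruhat cell $\mathcal B_w=N_wwP/P$ has compact boundary $\partial\mathcal B_w=\bigcup_{v<w}\mathcal B_v$.

Let $S\in I(-\lambda)$, and let $U\subset G$ be open with
$$U\,\partial\mathcal B_w\cap\operatorname{supp}S=\emptyset. \tag{2}$$
Then the integrand in
$$R_wS(x)=\int_{N_w}S(xnw)\,dn\qquad(x\in UP)$$
has compact support, locally uniformly in $x$. So $R_wS$ is smooth. Viewing the integral as one over $N/(N\cap wNw^{-1})$ and changing variables gives
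$$R_wS(xman)=a^{w\lambda-\rho}R_wS(x). \tag{3}$$

**Lemma 1.** *Suppose $\operatorname{Re}\lambda$ is dominant and (2) holds. If $R_wS=0$ on $U$, then $S=0$ on $U\mathcal B_w$.*

*Proof. Step 1: rank one, with $w=s$ the reflection.* We show that $S=0$. We may assume $1\in U$. Parametrize $A$ by $a_t$ so that the indivisible positive root takes the value $t$, and regard $\lambda$ and $\rho$ as numbers.

The function $F(x)=\langle S,\sigma_\lambda(x)\mathbf 1_\lambda\rangle$ is a Laplace eigenfunction on $X$. In the coordinates $\bar na_t$, its equation is
$$(\partial_t^2+2\rho\,\partial_t+e^{-2t}Q_1+e^{-4t}Q_2)F=(\lambda^2-\rho^2)F,$$
where $Q_1,Q_2$ are differential operators on $\bar N$.

Let $\delta_y$ be the dilations of $N$, so that $\delta_{e^{-t}}n=a_{-t}na_t$. They are polynomial in $y\in\mathbb R$. For $\bar n$ near $1$,
$$F(\bar na_t)=e^{-(\lambda+\rho)t}v(\bar n,e^{-t}),\qquad 
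v(\bar n,y)=\int_NS(\bar nns)\,\mathbf 1_\lambda\big((\delta_yn)s\big)\,dn.$$
By (2), the integration is over a fixed compact set. Hence $v$ is smooth, and real analytic in $y\in\mathbb R$. It satisfies
$$\big((y\partial_y)^2+2\lambda\, y\partial_y+y^2Q_1+y^4Q_2\big)v=0.$$
Its Taylor coefficients at $y=0$ therefore obey
$$k(k+2\lambda)v_k=-Q_1v_{k-2}-Q_2v_{k-4}.$$

The leading coefficient $v_0=R_sS$ vanishes. Since $\operatorname{Re}\lambda\ge0$, we have $k(k+2\lambda)\neq0$ for $k\ge1$, including at the threshold $\lambda=0$. So all $v_k$ vanish, that is, $F$ decays superexponentially near this boundary point.

Analyticity in $y$ gives $v=0$. Thus the real analytic function $F$ vanishes on an open set, hence everywhere. By (K), $S=0$.

*Step 2: induction on the length of $w$.* The case $w=1$ is trivial. Write $w=sw'$, where $s$ is the reflection in a simple root $\alpha$ and $\ell(w)=\ell(w')+1$. Put $P^\alpha=P\cup PsP$ and $U'=UP^\alpha$.

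If $v<w'$, then both $v<w$ and $sv<w$. Hence $U'\partial\mathcal B_{w'}\subset U\partial\mathcal B_w$, and $S'=R_{w'}S$ is defined on $U'$. It vanishes on $U$, because $\mathcal B_{w'}\subset\partial\mathcal B_w$. Since $N_w=N_s\cdot sN_{w'}s^{-1}$, the function $R_sS'$ is a constant multiple of $R_wS$. So it also vanishes on $U$.

Let $G_\alpha$ be the rank one subgroup attached to $\alpha$, and fix $x\in U$. By (3), the function $S'(x\,\cdot)$ on $G_\alpha$ belongs to the principal series of $G_\alpha$ whose parameter is the restriction of $-w'\lambda$. As $w'^{-1}\alpha>0$, we have $\operatorname{Re}\langle w'\lambda,\alpha\rangle\ge0$. Step 1 gives $S'=0$ on $xG_\alpha P=xP^\alpha$.

Thus $S'=0$ on $U'$. By induction, $S=0$ on $U'\mathcal B_{w'}\supset U\mathcal B_w$. ∎

We next turn Lemma 1 into a lower bound on the whole closed chamber. For $T\in I(-\lambda)^{-\infty}$ and $\psi\in C_c^\infty(G)$, put
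$$T_\psi(y)=\int_G\psi(x)T(xy)\,dx.$$
Then $T_\psi\in I(-\lambda)$, and $\langle T_\psi,f\rangle=\int\psi(x)\langle T,\sigma_\lambda(x)f\rangle\,dx$.

Fix $w$. A *ball* in $N_w$ or $\bar N_w$ means the exponential of a ball centred at $0$, for an inner product making the root spaces orthogonal. A **test** is a triple $(\psi,\varphi,\zeta)$ chosen from the following countable families:

- $\psi(x)=\psi_j(xg'^{-1})$, where $(\psi_j)$ is a fixed smooth approximate identity and $g'$ lies in a fixed countable dense subset of $G$;
- $\varphi$ belongs to a fixed nonnegative smooth approximate identity on $\bar N_w$;
- $\zeta$ belongs to a fixed sequence in $C_c^\infty(N_w)$ whose $k$-th term equals $1$ on the ball of radius $k$.

A test defines $f_\lambda\in I(\lambda)$, supported in $w\bar NP/P$, by $f_\lambda(\bar nnw)=\varphi(\bar n)\zeta(n)$. Set
$$\Phi(H)=e^{(\rho-w\lambda)(H)}\langle T_\psi,\sigma_\lambda(e^H)f_\lambda\rangle. \tag{4}$$

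**Lemma 2.** *Let $\operatorname{Re}\lambda$ be dominant. Suppose $\operatorname{supp}T$ meets $g\mathcal B_w$ but not $g\,\partial\mathcal B_w$. For every neighbourhood $U$ of $g$, there is a test with $\operatorname{supp}\psi\subset U$ such that:*

*(P1) $\Phi(0)\ne0$, and $\frac13|\Phi(0)|\le|\Phi(H)|\le3|\Phi(0)|$ for all $H\in\mathfrak a^+$.*

*(P2) If $H_0$ lies in the relative interior of a convex cone $C\subset\mathfrak a^+$, then $\Phi(H+tH_0)$ converges to a constant as $t\to\infty$, locally uniformly in $H\in\operatorname{span}C$.*

*Proof.* Choose an open $U_1\ni g$, with compact closure in the interior of $U$, such that $\overline{U_1}\,\partial\mathcal B_w$ misses $\operatorname{supp}T$. For large $j$, the function $T_{\psi_j}$ satisfies (2) on $U_1$ and is not identically zero on the open set $U_1\mathcal B_w$. Also $(\operatorname{supp}\psi_j)U_1\subset U$.

By Lemma 1, there is $g'\in U_1$ in our dense set with $z=R_wT_{\psi_j}(g')\neq0$. Let $\psi=\psi_j(\cdot\,g'^{-1})$ and $S=T_\psi=T_{\psi_j}(g'\,\cdot)$.

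Choose a closed ball $\bar B\subset\bar N_w$ so small that $g'\bar B\subset U_1$ and $|R_wS-z|\le|z|/2$ on $\bar B$. There is then a ball $B\subset N_w$ such that $S(\bar nnw)=0$ whenever $\bar n\in\bar B$ and $n\notin B$. Take $\varphi$ supported in $\bar B$, and $\zeta=1$ on $B$.

Let $a=e^H$ with $H\in\mathfrak a^+$. Conjugation by $a$ on $\bar N_w$ has Jacobian $a^{-\rho-w\rho}$. Therefore
$$\begin{aligned}
\langle S,\sigma_\lambda(a)f_\lambda\rangle
&=a^{w\lambda+w\rho}\iint S(\bar nnw)\,\varphi(a^{-1}\bar na)\,\zeta(a^{-1}na)\,d\bar n\,dn\\
&=a^{w\lambda-\rho}\iint S(a\bar na^{-1}nw)\,\varphi(\bar n)\,\zeta(a^{-1}na)\,d\bar n\,dn.
\end{aligned}$$
Since $a\bar Ba^{-1}\subset\bar B$ and $a^{-1}Ba\subset B$, the factor $\zeta$ equals $1$ wherever the rest of the integrand is nonzero. We obtain the exact formula
$$\Phi(H)=\int_{\bar N_w}\varphi(\bar n)\,R_wS(e^H\bar ne^{-H})\,d\bar n.$$

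Hence $|\Phi(H)-z|\le|z|/2$, which gives (P1). A positive root that vanishes at $H_0$ vanishes on $\operatorname{span}C$, and all other positive roots tend to $+\infty$ along $H+tH_0$. This gives (P2). ∎

## 3. A Rellich theorem for discrete subgroups

In this section $\Gamma$ is any discrete subgroup. Let $C\subset\mathfrak a^+$ be a nonzero closed convex cone, and let $dH$ be Lebesgue measure on $\mathfrak c=\operatorname{span}C$.

Call an open set $U\subset G$ **$C$-wandering** if $\gamma Ue^CK$ meets $Ue^CK$ for only finitely many $\gamma\in\Gamma$. Call $g\in G$ $C$-wandering if it has such a neighbourhood.

**Lemma 3.** *Let $\Omega$ be a compact subset of a $C$-wandering set. For a right $K$-invariant function $F\ge0$ in $L^2(\Gamma\backslash G)$, put $\tilde F(H)=e^{\rho(H)}\int_\Omega F(xe^H)\,dx$. Then*
$$\sup_C\tilde F^2+\int_C\tilde F^2\,dH\le c\,\|F\|^2_{L^2(\Gamma\backslash G)}.$$

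*Proof.* We first show that, for right $K$-invariant $F_1$ on $G$ and $a\in e^{\mathfrak a^+}$,
$$\int_\Omega|F_1(xa)|^2dx\le c\,a^{-2\rho}\int_G|F_1|^2.$$
By a finite covering and left translation, we may assume for this that $\Omega$ lies in the open cell $\bar NANM$. Write $x=pnm$ with $p\in\bar NA$. The element $a^{-1}na$ stays bounded, so $F_1(xa)=F_1(pap_1)$ with $p_1\in\bar NA$ bounded and independent of $p$. Right translation by $ap_1$ multiplies the left Haar integral on $\bar NA\simeq X$ by $O(a^{-2\rho})$. The inequality follows.

Apply it to the restriction of $F$ to $\Omega e^HK$. With Cauchy–Schwarz, this gives $\tilde F(H)^2\le c\int_{\Omega e^HK}F^2$.

A point $y$ lies in $\Omega e^HK$ only if $H$ is within bounded distance of $\kappa(y)$. So both terms in the statement are at most $c\int_{\Omega e^CK}F^2$. The projection $\Omega e^CK\to\Gamma\backslash G$ has bounded multiplicity, which finishes the proof. ∎

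### Boundary distributions

Fix $u\in L^2(\Gamma\backslash X)$ and put $\mu=\mu_u$. By (K), the $(\mathfrak g,K)$-module of $\pi_\lambda$ is a quotient of that of $I(\lambda)$. The Casselman–Wallach theorem [Wa, Chapter 11] says that a morphism of Harish-Chandra modules extends continuously to the smooth globalizations. We obtain a continuous $G$-map $J_\lambda:I(\lambda)\to\pi_\lambda$ sending $\mathbf 1_\lambda$ to the unit spherical vector.

For a fixed $K$-finite $f\in C^\infty(K/M)$, the field $\lambda\mapsto J_\lambda f$ is measurable. Indeed, (K) lets us write, locally in $\lambda$,
$$f=\sum_i c_i(\lambda)\,\mathrm{pr}\,\sigma_\lambda(D_i)\mathbf 1_\lambda.$$
Here the $D_i\in U(\mathfrak g)$ are fixed, $\mathrm{pr}$ projects onto finitely many $K$-types, and the $c_i$ are continuous.

For each $\lambda$ there is an integer $p\ge|\lambda|$ such that $\|J_\lambda f\|\le p\|f\|_{H^p(K/M)}$ for all $f$. All our assertions concern $\mu$-null sets. So we may restrict $\mu$ to the measurable set on which one fixed $p$ works. The maps $J_\lambda$ then assemble into a bounded $G$-map
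$$\mathcal J:L^2(\mu;H^p(K/M))\longrightarrow L^2(\Gamma\backslash G).$$

Let $q=p+\dim G+1$ and $\mathbf f\in L^2(\mu;H^q)$. The Lie algebra acts by first order operators on $K/M$, uniformly in $\lambda$. So $\mathcal J\mathbf f$ has $\dim G+1$ derivatives in $L^2$. Sobolev embedding on $G$ and on $K$ shows that it is continuous, and that
$$|\mathcal J\mathbf f(1)|+\Big\|\sup_{k\in K}|\mathcal J\mathbf f(\cdot\,k)|\Big\|_{L^2(\Gamma\backslash G)}\le c\|\mathbf f\|_{L^2(\mu;H^q)}. \tag{5}$$

By the Riesz representation theorem and equivariance, there is a family $(T_\lambda)\in L^2(\mu;H^{-q})$ with
$$\mathcal J\mathbf f(x)=\int\langle T_\lambda,\sigma_\lambda(x)\mathbf f_\lambda\rangle\,d\mu(\lambda). \tag{6}$$
We regard $T_\lambda$ as an element of $I(-\lambda)^{-\infty}$. It is nonzero for almost every $\lambda$, because $\|\mathcal J(b\mathbf 1)\|=\|b\|$ for all $b\in L^2(\mu)$.

Let $Y(w,C)$ be the set of $\lambda$ for which there is a $C$-wandering $g$ such that $\operatorname{supp}T_\lambda$ meets $g\mathcal B_w$ but not $g\,\partial\mathcal B_w$.

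**Proposition 4.**

*(i) For $\mu$-almost every $\lambda\in Y(w,C)$, we have $w\operatorname{Re}\lambda\le0$ on $C$.*

*(ii) If $Z\subset\mathfrak c^*$ is Lebesgue null, then $\{\lambda\in Y(w,C):w\lambda|_{\mathfrak c}\in iZ\}$ is $\mu$-null.*

*Proof.* Fix $H_0$ in the relative interior of $C$. Consider a test whose $\psi$ is supported in a $C$-wandering set. Let $\Phi_\lambda$ be the function (4) for $T_\lambda$. Let $E$ be the measurable set of $\lambda$ for which (P1) holds, and (P2) holds for this $C$ and $H_0$. By Lemma 2, countably many such sets cover $Y(w,C)$. So it suffices to prove both claims on $E$.

For $b\in L^2(\mu)$, take $\mathbf f_\lambda=b(\lambda)f_\lambda$. By (6),
$$I_b(H):=\int b(\lambda)e^{w\lambda(H)}\Phi_\lambda(H)\,d\mu=e^{\rho(H)}\int_G\psi(x)\,\mathcal J\mathbf f(xe^H)\,dx.$$
Lemma 3 and (5) give
$$\sup_C|I_b|^2+\int_C|I_b|^2\,dH\le c\|b\|^2. \tag{7}$$

(i) By duality in $b$ and (P1),
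$$\int_Ee^{2w\operatorname{Re}\lambda(H)}|\Phi_\lambda(0)|^2d\mu\le9c\qquad(H\in C).$$
Let $H\to\infty$ along a countable dense set of rays in $C$. This proves (i). Taking $H=0$ shows that $\Phi_\lambda(0)$ is square-integrable on $E$.

(ii) We may take $Z$ Borel. Put $E'=\{\lambda\in E:w\lambda|_{\mathfrak c}\in iZ\}$. Let $\Phi_\lambda^\infty$ be the limit in (P2), which is nonzero by (P1). Apply (7) to
$$b_t=1_{E'}\,\overline{\Phi^\infty_\lambda}\,e^{-tw\lambda(H_0)},$$
whose norm is independent of $t$.

For each $H\in\mathfrak c$, we have $H+tH_0\in C$ for large $t$. By (P1) and dominated convergence,
$$I_{b_t}(H+tH_0)\longrightarrow\int_{E'}e^{w\lambda(H)}|\Phi^\infty_\lambda|^2\,d\mu.$$
By Fatou's lemma and (7), this limit belongs to $L^2(\mathfrak c)$. It is the Fourier transform of a finite positive measure carried by the null set $Z$. By Plancherel's theorem that measure is absolutely continuous, so it is zero. Hence $\mu(E')=0$. ∎

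## 4. Wandering directions of transverse groups

Now let $\Gamma$ be $\theta$-transverse, and fix an admissible $\omega$.

By the Cartan–Helgason theorem [He, V.4.1], there is a finite-dimensional irreducible spherical representation $V$ with highest restricted weight $\omega$. Its highest weight space is a line $\mathbb Cv_+$, fixed by $P_\theta$. Put $v_-=w_0v_+$. Give $V$ a $K$-invariant Hermitian norm for which the weight spaces $V_\chi$ are orthogonal.

Since $\iota\omega=\omega$, the space $V$ also has a nondegenerate invariant bilinear form $(\cdot,\cdot)$. It pairs $V_\chi$ with $V_{-\chi}$.

Let $\mathcal L$ be the image of $\Lambda_\theta$ under $gP_\theta\mapsto\mathbb Cgv_+$. We represent its lines by nonzero vectors. Distinct elements $v,v'$ of $\mathcal L$ satisfy $(v,v')\ne0$, by transversality.

For $0\neq v\in V$ and $H\in\mathfrak a$, set
$$h(v,H)=\min\{\chi(H):v\text{ has a nonzero component in }V_\chi\}.$$
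This is continuous and concave in $H$, and only finitely many functions $h(v,\cdot)$ occur. We need two further properties.

- If $(v,v')\neq0$, then $h(v,\cdot)+h(v',\cdot)\le0$.
- If $v\in\mathbb C^*Nwv_+$, then $v$ has a nonzero component in $V_{w\omega}$, and $h(v,\cdot)=w\omega$ on $\mathfrak a^+$. By the Bruhat decomposition, for $v\in\mathbb C^*Gv_+$ the function $h(v,\cdot)$ agrees on each Weyl chamber with an element of $W\omega$.

For $g\in G$, define
$$\mathcal W_g=\{H\in\mathfrak a:h(g^{-1}v,H)\le0\text{ for all }v\in\mathcal L\}.$$
Then $\mathcal W_{gw^{-1}}=w\mathcal W_g$. By the first property, the complement of $\mathcal W_g$ is the **disjoint** union of the open convex cones
$$O_v=\{H:h(g^{-1}v,H)>0\},\qquad v\in\mathcal L.$$
None of them contains $0$, and $\partial O_v\subset\mathcal W_g$.

A **cell** is a nonzero closed face of the arrangement formed by the root hyperplanes and the hyperplanes $\ker w\omega$. There are finitely many cells. By the second property, $\mathcal W_g$ is a union of cells and $\{0\}$.

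**Lemma 5.** *If a cell $C$ lies in $\mathcal W_g\cap\mathfrak a^+$, then $g$ is $C$-wandering.*

*Proof.* Otherwise there are distinct $\gamma_j\in\Gamma$ with
$$g_j^{-1}\gamma_jg_j'=e^{H_j}k_je^{-H_j'},\qquad g_j,g'_j\to g,\quad H_j,H'_j\in C,\quad k_j\in K. \tag{8}$$
Take Cartan decompositions $\gamma_j=l_ja_jl'_j$, and pass to a subsequence with $l_j\to l$ and $l'_j\to l'$.

For each weight $\chi\ne\omega$, the difference $\omega-\chi$ is a sum of simple roots including one from $\theta$. So $a_j/\|a_j\|$ tends to the projection onto $\mathbb Cv_+$. Consequently
$$\gamma_j/\|\gamma_j\|\longrightarrow c\,(v',\cdot)\,v,\qquad c\ne0,\quad v=lv_+,\quad v'=l'^{-1}v_-.$$
Both $v$ and $v'$ lie in $\mathcal L$. They are the limit points of $(\gamma_j)$ and $(\gamma_j^{-1})$.

Let $\chi,\chi'\in W\omega$ agree on $\mathfrak a^+$ with $h(g^{-1}v,\cdot)$ and $h(g^{-1}v',\cdot)$. Both are nonpositive on $C$. The limit of $g_j^{-1}\gamma_jg'_j/\|\gamma_j\|$ has a nonzero block from $V_{-\chi'}$ to $V_\chi$. But this block of the right side of (8) has norm at most $e^{\chi(H_j)+\chi'(H_j')}\le1$, while $\|\gamma_j\|\to\infty$. This is a contradiction. ∎

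**Lemma 6.** *If $\nu\in\mathfrak a^*$ is dominant and $\nu\le0$ on $\mathcal W_g$, then $\nu\in\mathbb R_{\ge0}\,\omega$. Moreover, $\nu$ vanishes on some $(r-1)$-dimensional cell contained in $\mathcal W_g$.*

*Proof.* Suppose $\nu=0$. Either $\mathcal W_g=\mathfrak a$, or $\mathcal W_g$ contains the boundary of a nonempty $O_v$. In both cases it contains an $(r-1)$-dimensional cell.

Suppose $\nu\neq0$. The connected set $\{\nu>0\}$ misses $\mathcal W_g$, so it lies in a single $O_v$. An open convex cone other than $\mathfrak a$ cannot strictly contain an open half-space. Hence $O_v=\{\nu>0\}$, and $\ker\nu=\partial O_v\subset\mathcal W_g$.

The function $h(g^{-1}v,\cdot)$ vanishes on $\ker\nu$. So $\ker\nu$ is covered by the hyperplanes $\ker w\omega$, and therefore equals one of them. In particular it is a union of cells. Since $\nu$ and $\omega$ are dominant and $-\omega\in W\omega$, we get $\nu\in\mathbb R_{>0}\,\omega$. ∎

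The last lemma is needed only for Theorem A(c).

**Lemma 7.** *If $\omega$ is as in $(*)$, then some $\mathcal W_g$ has nonempty interior.*

*Proof.* Suppose not. Then $\mathcal L\neq\emptyset$, and after conjugating $\Gamma$ we may assume $v_+\in\mathcal L$. Let $N_\omega$ be the unipotent radical of the stabilizer of $\mathbb Cv_+$. Its roots are those with $\langle\cdot,\omega\rangle>0$. Every other line of $\mathcal L$ is $\mathbb Cnv_-$ for a unique $n\in N_\omega$. These elements $n$ form a $\sigma$-compact set $\mathcal N$.

Let $H\in\ker\omega$ be regular. Write $N_\omega=N^+N^-$ according to the signs of the roots at $H$, and put $d(H)=\dim N^-$. For $n=n^+n^-$, we have $h(nv_-,H)=h(n^-v_-,H)$. If $n^-\neq1$, then $n^-v_--v_-$ is nonzero and all its weights are negative at $H$. Thus
$$h(nv_-,H)\ge0\iff n\in N^+,$$
and in that case $h(nv_-,\cdot)=-\omega$ near $H$.

We claim that the projection $p_H:\mathcal N\to N_\omega/N^+\simeq\mathbb R^{d(H)}$ is bijective.

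For injectivity, let $n,n'\in\mathcal N$ with $n^{-1}n'\in N^+$, and take $g=n$. The cones $O_{nv_-}$ and $O_{n'v_-}$ both contain the points near $H$ where $\omega<0$. So $n=n'$.

For surjectivity, let $g\in N_\omega$. Choose $H_j\to H$ outside $\mathcal W_g$ with $\omega(H_j)<0$. Along a subsequence, a single $v\in\mathcal L$ satisfies $h(g^{-1}v,H_j)>0$. It is not $v_+$, because $g^{-1}v_+=v_+$. So $v=nv_-$ with $h(g^{-1}nv_-,H)\ge0$, which means $n\in gN^+$.

By Baire's theorem, the image under $p_H$ of some compact subset of $\mathcal N$ has interior. For any other regular $H'\in\ker\omega$, the map $p_{H'}p_H^{-1}$ then injects an open subset of $\mathbb R^{d(H)}$ continuously into $\mathbb R^{d(H')}$. Invariance of domain gives $d(H)\le d(H')$. So $d$ is constant.

However, by $(*)$, the only roots vanishing at a generic point of $\ker\omega\cap\ker\alpha$ are multiples of $\alpha$. Crossing $\ker\alpha$ there, inside $\ker\omega$, changes $d$. This is a contradiction. ∎

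## 5. Proof of Theorem A

Fix any admissible $\omega$. Discard a null set, so that $T_\lambda\neq0$ and Proposition 4(i) holds for all $w$ and all cells in $\mathfrak a^+$. Fix a remaining $\lambda$, put $\nu=\operatorname{Re}\lambda$, and choose $g$ with $gP\in\operatorname{supp}T_\lambda$.

Let $C'\subset\mathcal W_g$ be a cell. Choose $w$ with $C=wC'\subset\mathfrak a^+$. By Lemma 5, the point $g'=gw^{-1}$ is $C$-wandering. The set $g'\mathcal B_w$ contains $gP$.

Choose $w'\le w$ minimal such that $g'\mathcal B_{w'}$ meets $\operatorname{supp}T_\lambda$. Then $\lambda\in Y(w',C)$. Since $\nu$ is dominant, $w'\nu-w\nu$ is a nonnegative combination of positive roots. Together with Proposition 4(i), this gives
$$w\nu\le w'\nu\le0\quad\text{on }C. \tag{9}$$
Hence $\nu\le0$ on $\mathcal W_g$. By Lemma 6,
$$\operatorname{Re}\lambda\in\mathbb R_{\ge0}\,\omega\quad\text{for $\mu$-almost every }\lambda. \tag{10}$$

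**(a)** Take for $C'$ the $(r-1)$-dimensional cell from Lemma 6. Then $w\nu=0$ on $C$, so (9) forces $w'\nu=0$ on $C$. Thus almost every $\lambda$ belongs to one of finitely many sets $Y(w',C)$, with $\dim\mathfrak c=r-1$ and $w'\lambda|_{\mathfrak c}$ purely imaginary.

If $Z$ has zero $(r-1)$-dimensional Hausdorff measure, then its linear image $(w'Z)|_{\mathfrak c}$ is Lebesgue null in $\mathfrak c^*$. Proposition 4(ii) gives $\mu\{\operatorname{Im}\lambda\in Z\}=0$.

Since $r\ge2$, we may take $Z$ to be a point. So no $\mu_u$ has an atom, which excludes joint eigenfunctions and irreducible spherical subrepresentations. A nonzero finite-dimensional Laplace eigenspace would contain a joint eigenfunction, so there is none.

**(b)** Let $\lambda=s\omega+i\eta$ with $s>0$. By (1), some $w\in W$ satisfies $w\omega=-\omega$ and $w\eta=\eta$. In particular $\eta\perp\omega$. If $\theta=\theta_\beta$, take $\omega$ to be a multiple of $\beta$. Then (10) gives the second claim.

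Otherwise, choose $\omega$ non-orthogonal to every element of $\theta$. It is not a multiple of a root. Every reflection in $W$ is a root reflection, so the element $w$ above is neither a reflection nor the identity. Its fixed space therefore has codimension at least two. Thus $\eta$ lies in a fixed finite union of subspaces of dimension at most $r-2$. By (a) and (10), $\operatorname{Re}\lambda=0$ almost everywhere, so $L^2(\Gamma\backslash G)$ is tempered.

**(c)** The weight $\omega$ in $(*)$ is not a multiple of a root. The preceding argument shows that $\mu$ is carried by $i\mathfrak a^*$.

By Lemmas 7 and 5, there are an $r$-dimensional cell $C\subset\mathfrak a^+$ and a $C$-wandering point $g$. The sets $g\mathcal B_w$ cover $G/P$, so almost every $\lambda$ belongs to some $Y(w,C)$. Proposition 4(ii) now says that $\mu$ is absolutely continuous. So is its image under $i\eta\mapsto|\rho|^2+|\eta|^2$, which is the spectral measure of the Laplacian.

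It remains to check the examples. If $\theta$ contains three $\iota$-orbits, choose an admissible $\omega$ outside all planes spanned by two roots. Any root $\alpha$ with $\langle\alpha,\omega\rangle>0$ then satisfies $(*)$.

For $\mathrm{SL}_n$ with $n\ge5$ and $\theta\ne\{\alpha_1,\alpha_{n-1}\}$, the set $\theta$ contains some $\alpha_k$ with $2\le k\le n/2$. Take
$$\omega=2\sum_{i\le k}(e_i-e_{n+1-i}),\qquad\alpha=e_1-e_{k+1}.$$
For $x\ne0$, the vector $x\omega+y\alpha$ has at least three nonzero coordinates, so it is not a root. ∎

## 6. Proof of Theorem B

We deform a reducible representation in a direction that shortens its average length. Notation is local to this section.

### The Fuchsian connection

Let $\Sigma$ be a closed oriented hyperbolic surface, and let $E$ be a complex line bundle with $E^{\otimes2}=T\Sigma$. Give $E$ the induced metric and unitary connection $D$. Regard it as a real plane bundle with complex structure $J$.

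A local unit section $e$ gives the frame $(e,Je)$ of $E$, and a coframe $(\vartheta_1,\vartheta_2)$ dual to $(e^2,ie^2)$. In these frames, put
$$\Psi=\frac12\begin{pmatrix}\vartheta_1&\vartheta_2\\ \vartheta_2&-\vartheta_1\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The form $\Psi$ is globally defined. The connection $\nabla=D+\Psi$ is the standard flat connection, whose holonomy $j:\pi_1\Sigma\to\mathrm{SL}_2(\mathbb R)$ lifts the uniformization. With $*\vartheta_1=\vartheta_2$,
$$\nabla J=[\Psi,J]=2*\Psi. \tag{11}$$

Write $d$ for the exterior derivative induced by $\nabla$ on any associated bundle. By Poincaré duality, $H^2(\Sigma;\cdot)$ vanishes for $E$, $E^*$ and $\mathfrak{sl}(E)$.

By Riemann–Roch, $K_\Sigma\otimes E^{-1}$ has a nonzero holomorphic section. Its conjugate is a $D$-closed $E$-valued $(0,1)$-form, locally
$$u_0=\begin{pmatrix}a\vartheta_1+b\vartheta_2\\ b\vartheta_1-a\vartheta_2\end{pmatrix}.$$
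Put $q=a^2+b^2$. Direct computation gives
$$\Psi\wedge u_0=0,\qquad u_0\wedge u_0^T=qJ\,\mathrm{vol},\qquad \operatorname{tr}\big(u_0\wedge(Ju_0)^T\big)=2q\,\mathrm{vol}. \tag{12}$$
So $u_0$ and $Ju_0$ are closed for both $D+\Psi$ and $D-\Psi$. Their transposes are therefore closed $E^*$-valued forms.

### The deformation

For one-forms $B,u,v$ with values in $\operatorname{End}E$, $E$ and $E^*$, consider the volume-preserving connection
$$\nabla_\varepsilon=(\nabla\oplus d)+\begin{pmatrix}\varepsilon^2B&\varepsilon u\\ \varepsilon v&-\varepsilon^2\operatorname{tr}B\end{pmatrix}$$
on $E\oplus\mathbb R$. With $t=\varepsilon^2$, it is flat provided that
$$\begin{aligned}
dB+u\wedge v+t\,B\wedge B&=0,\\
du+t(B\wedge u-u\wedge\operatorname{tr}B)&=0,\\
dv+t(v\wedge B-\operatorname{tr}B\wedge v)&=0.
\end{aligned}$$
The lower right entry of the curvature then vanishes because the curvature is trace-free.

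Choose a trace-free $B_0$ with $dB_0=qJ\,\mathrm{vol}$. Then $(B_0,u_0,-u_0^T)$ solves the system at $t=0$. The linearization there, between the Sobolev spaces $H^5$ and $H^4$, is
$$(\dot B,\dot u,\dot v)\longmapsto(d\dot B-\dot u\wedge u_0^T+u_0\wedge\dot v,\ d\dot u,\ d\dot v).$$

This map is onto. The last two components can be prescribed because $H^2$ vanishes. The only obstruction to solving for $\dot B$ is then the integral of the trace. By (12), we can remove it by adding a multiple of the closed form $(Ju_0)^T$ to $\dot v$.

The implicit function theorem gives solutions
$$(B,u,v)=(B_0,u_0,-u_0^T)+O(\varepsilon^2)\quad\text{in }C^3.$$
Their holonomies $h_\varepsilon:\pi_1\Sigma\to\mathrm{SL}_3(\mathbb R)$ converge to the Borel Anosov representation $h_0=j\oplus1$. The Anosov condition is open [GW]. So, for small $\varepsilon$, the representation $h_\varepsilon$ is Borel Anosov, and hence discrete and faithful.

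### The critical exponent

The symmetric part of $\nabla_\varepsilon$ is
$$\Psi_\varepsilon=(\Psi+\varepsilon^2B_0^{\rm sym})\oplus0+O(\varepsilon^3).$$
For a unit tangent vector $\xi$, let $\ell_\varepsilon(\xi)$ be the difference between the largest and smallest eigenvalues of $\Psi_\varepsilon(\xi)$. At $\varepsilon=0$ the eigenvalues are $\frac12,0,-\frac12$. First order perturbation theory gives, uniformly in $\xi$,
$$\ell_\varepsilon(\xi)=1+2\varepsilon^2\operatorname{tr}\big(B_0(\xi)\Psi(\xi)\big)+O(\varepsilon^3).$$

Apply Stokes' theorem to $\operatorname{tr}(B_0J)$. By (11),
$$2\int_\Sigma\operatorname{tr}(B_0\wedge*\Psi)=\int_\Sigma\operatorname{tr}(dB_0\,J)=-2\int_\Sigma q.$$
So the mean of $\ell_\varepsilon$ for the Liouville probability measure is
$$\bar\ell=1-\frac{\varepsilon^2}{\operatorname{area}\Sigma}\int_\Sigma q+O(\varepsilon^3),$$
which is less than $1$ for small $\varepsilon\neq0$. Fix $L$ with $\bar\ell<L<1$.

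In $\mathrm{SL}_3(\mathbb R)$ we have $\rho(\kappa(g))=\log(\|g\|\,\|g^{-1}\|)$. For parallel transport along a geodesic segment, this quantity is at most the integral of $\ell_\varepsilon$ over the segment. By invariance of Liouville measure and Markov's inequality, the segments of length $R$ on which that integral is at most $LR$ have measure at least $1-\bar\ell/L$.

Lift these segments to start in a compact fundamental domain $\mathcal D\subset\mathbb H^2$. Each ends in a translate $\gamma\mathcal D$ with $\rho(\kappa(h_\varepsilon\gamma))\le LR+c$. The segments ending in any one translate have measure $O(e^{-R})$. Hence
$$\#\{\gamma:\rho(\kappa(h_\varepsilon\gamma))\le LR+c\}\ge c'e^{R}$$
for some $c'>0$. Therefore $\delta_\rho\ge1/L>1$.

### Zariski density

A subgroup of $\mathrm{SL}_3(\mathbb R)$ that is neither virtually solvable nor Zariski dense preserves a line, a plane, or a nondegenerate quadratic form. Suppose one of these holds for a sequence $\varepsilon\to0$ with $\varepsilon\ne0$.

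Suppose first that $h_\varepsilon$ preserves a form $Q_\varepsilon$. Rescale $Q_\varepsilon$ and $Q_\varepsilon^{-1}$ separately to unit norm, and pass to limits. The limits are nonzero $h_0$-invariant symmetric forms on $\mathbb R^3$ and its dual, so both are multiples of $\operatorname{diag}(0,0,1)$. Their product is not scalar, although it is a limit of scalar matrices. This is impossible.

Suppose next that $h_\varepsilon$ preserves a line. The corresponding parallel line bundle converges uniformly to $0\oplus\mathbb R$, the only parallel line bundle at $\varepsilon=0$. So it is spanned by a section $(\tau_\varepsilon,1)$ with $\tau_\varepsilon\to0$ uniformly. Being parallel means
$$\nabla\tau_\varepsilon+\varepsilon^2B\tau_\varepsilon+\varepsilon u=\tau_\varepsilon(\varepsilon v\tau_\varepsilon-\varepsilon^2\operatorname{tr}B).$$
Thus $\nabla\tau_\varepsilon=-\varepsilon u_0+o(\varepsilon)$. Wedge with the closed form $(Ju_0)^T$, take the trace and integrate. By (12), we get $0=-2\varepsilon\int q+o(\varepsilon)$, which is impossible.

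The same argument for the dual connection excludes an invariant plane. So $h_\varepsilon(\pi_1\Sigma)$ is Zariski dense for small $\varepsilon\neq0$. ∎
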